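\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\barC}{\bar{\mathcal C}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Reg}{Reg}
\title{Uniqueness of tangent flows in mean curvature flow:\\ cylinders over unstable minimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness of multiplicity-one tangent flows $\C\times\R^k$ without assuming that the regular minimal cone $\C$ is stable. The theorem applies to integral Brakke flows in any codimension, under a nonresonance condition and a Liouville property of $\C$. It follows from a one-sided \L{}ojasiewicz inequality for integral varifolds, whose two-sided version is false. The hypotheses are verified for every unstable quadratic cone, including the Clifford cone in $\R^4$, for every $k\ge0$ and every flow that is cyclic mod $2$. This also gives uniqueness of these cylinders as tangent cones of minimal hypersurfaces.
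\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main theorem}

Let $\C$ be a minimal cone with smooth link, and let $\barC:=\C\times\R^k$. Suppose that one tangent flow of a mean curvature flow is the static flow $\barC$ with multiplicity one. We ask whether the other tangent flows at the same point agree with it. For a static flow this is the uniqueness problem for cylindrical tangent cones.

Uniqueness is known for smooth multiplicity-one tangent flows that are compact \cite{Schulze}, round cylinders \cite{CM}, or asymptotically conical \cite{CS}. For singular cones it is known under a mean curvature bound \cite{Stolarski} and in several Lagrangian settings \cite{LSS,LiSz}. Fang and Han \cite{FH1,FH2} recently proved it for smooth embedded hypersurface flows when $\C$ is strictly stable and satisfies a nonresonance condition and a rigidity condition. Their work is our starting point.

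In the stationary setting, the case $k=0$ is due to Allard--Almgren \cite{AA} and Simon \cite{Simon83}. For $k\ge1$, the theorems of Simon \cite{Simon94}, Sz\'ekelyhidi \cite{Sz}, Firester--Tsiamis--Wang \cite{FTW}, and Collins--Li \cite{CL} all concern area-minimizing cross-sections. Simon's decay theorem \cite{Simon93} allows unstable cross-sections. It needs points of full density close to every point of the axis, however, and a single tangent cone does not provide these.

Stability is a serious restriction. By Simons' theorem \cite{Simons}, it excludes every nonflat regular hypercone of dimension between three and six. In particular it excludes the Clifford cone, which has least density among nonflat regular minimal cones in $\R^4$ \cite{MN}. An unstable cone has infinite index and no Hardt--Simon foliation. Moreover, the usual \L{}ojasiewicz inequality can fail at $\barC$, as we show after Corollary~\ref{cor:shrinker}. Our main observation is that it can only fail in one direction: the unstable modes always \emph{lower} the Gaussian area. A flow approaches its tangent flow from above, so an upper bound for the Gaussian area is enough.

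\paragraph{Main result.}
Let $m\ge3$, $k\ge0$, $n:=m+k$, and $N>m$. Let $\C\subset\R^N$ be the cone over a closed, connected, embedded minimal submanifold $\Sigma^{m-1}\subset S^{N-1}$, and let $\Theta$ be its density. We write $Z=(x,y)\in\R^N\times\R^k$ and $r:=|x|$. On normal fields of $\Sigma$ in the sphere put
\[
\mathcal A_\Sigma\phi:=-\Delta^\perp\phi-\sum_{i,j}\langle A_{ij},\phi\rangle A_{ij},
\qquad K:=\ker\bigl(\mathcal A_\Sigma-(m-1)\bigr).
\]
Let $(\lambda_j,\phi_j)$ be an orthonormal eigensystem, and set $\nu_j^2:=(m-2)^2/4+\lambda_j$. We call the $j$th mode \textbf{oscillatory} if $\nu_j^2<0$. Such modes exist exactly when $\C$ is unstable. For the other modes put $\gamma_j:=-(m-2)/2+\nu_j$, with $\nu_j\ge0$.

A \textbf{fast filling} of $\C$ is a stationary integral $m$-varifold $W\ne|\C|$ in $\R^N$ whose blowdown is $|\C|$ and which satisfies
\begin{equation}\label{eq:fast}
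\int_{B_L}\dist(x,\C)^2\dd\|W\|=O(L^\sigma)\quad(L\to\infty)\qquad\text{for some }\sigma<2 .
\end{equation}
Thus $W$ approaches $\C$ faster than the Hardy rate $r^{-(m-2)/2}$. We use two conditions.

\begin{itemize}
\item \textbf{Nonresonance (H1).} Suppose that the $j$th mode is not oscillatory and $\gamma_j+2l+|\alpha|=1$ for some $l\in\mathbb Z_{\ge0}$ and $\alpha\in\mathbb Z_{\ge0}^k$. Then either $\gamma_j=1$, or $\gamma_j=0$ and $\phi_j$ is the normal part of a constant vector.
\item \textbf{Liouville property (H2).} The cone $\C$ has no fast filling.
\end{itemize}

Condition (H1) places no restriction on oscillatory modes, and it is automatic when $m=3$ and $k=0$. An integral varifold is \textbf{cyclic} if its associated mod $2$ flat chain has no boundary. A Brakke flow is cyclic if almost every slice is. Smooth flows and their limits are cyclic \cite{White}.

\begin{thm}[Uniqueness of tangent flows]\label{thm:main}
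Assume \textup{(H1)}. Let $(\mu_t)_{t<T}$ be an $n$-dimensional integral Brakke flow in a neighborhood of $X_0\in\R^{N+k}$. Suppose that one tangent flow at $(X_0,T)$ equals $|\barC|$ at negative times. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] Every tangent flow at $(X_0,T)$ equals $|\barC|$ at negative times.
\item[(ii)] For some fast filling $W$ of $\C$, the varifold $W\times\R^k$ is a limit of time slices under dilations and rigid motions. If the flow is cyclic, so is $W$.
\end{enumerate}
In particular, \textup{(H1)} and \textup{(H2)} imply uniqueness. For cyclic flows it suffices to exclude cyclic fast fillings.
\end{thm}

The hypotheses of \cite{FH1,FH2} imply (H1) and (H2). Indeed, if $W$ is a fast filling, then $W\times\R^k$ violates their weighted rigidity condition. So Theorem~\ref{thm:main} contains their uniqueness theorems, and it removes the assumptions of stability, smoothness of the flow, and codimension one.

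For $p,q\ge1$ let
\[
\C_{p,q}:=\{(x_1,x_2)\in\R^{p+1}\times\R^{q+1}:q|x_1|^2=p|x_2|^2\}.
\]
This cone is unstable exactly when $p+q\le5$.

\begin{cor}\label{cor:examples}
Let $p+q\le5$ and $k\ge0$. A multiplicity-one tangent flow $\C_{p,q}\times\R^k$ of a cyclic integral Brakke flow in $\R^{p+q+2+k}$ is unique, and the rescaled flow converges exponentially. In particular, a multiplicity-one tangent cone $\C_{p,q}\times\R^k$ of a cyclic stationary integral varifold is unique. If $p,q\ge2$, cyclicity is not needed.
\end{cor}

To our knowledge this is new for smooth flows even when $k=0$, and for stationary varifolds for every $k\ge1$. We do not settle the problem for all regular cones. Condition (H1) fails when $p+q=6$ and $k\ge1$, and (H2) fails for the Harvey--Lawson torus cone \cite{HL}.

The theorem follows from an inequality for a single varifold. Put
\[
\rho_{Z_0,h}:=(4\pi h)^{-n/2}e^{-|Z-Z_0|^2/(4h)},\qquad \rho:=\rho_{0,1},\qquad \Phi:=\mathbf H+Z^\perp/2 .
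\]
Let $10\le R<\infty$. Let $V$ be an integral $n$-varifold in $B_{3R}$ with weight $\mu$, extended by zero, and generalized mean curvature $\mathbf H\in L^2_{\rm loc}$. We call $(V,R)$ \textbf{admissible} if
\begin{equation}\label{eq:admissible}
\int_{B_1(Z_0)}\rho_{Z_0,h}\dd\mu\le\tfrac32\Theta\qquad(Z_0\in\R^{N+k},\ 0<h\le1).
\end{equation}
Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$, and $|\chi'|^2\le C\chi$. Define
\[
\dd\bar\mu:=\chi(|Z|/R)\rho\dd\mu,\qquad F:=\int\dd\bar\mu,\qquad
G^2:=\int|\Phi|^2\dd\bar\mu+e^{-R^2/5}.
\]
The \textbf{reference cylinders} are $\barC_z:=e^{\mathsf A}(\C_a\times\R^k)$, where $z=(a,\mathsf A)$ is small in $K\times\mathfrak{so}(N+k)$. Here $\C_a$ is the Lyapunov--Schmidt family recalled in Section~\ref{sec:prelim}, with residual $q(a)$ and \L{}ojasiewicz exponent $\theta\in(0,1/2]$. Put $D_z^2:=\int\dist(Z,\barC_z)^2\dd\bar\mu$.

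Let $\mathcal V$ be a family of admissible pairs. A \textbf{blowup} of $\mathcal V$ is a varifold limit on $\R^{N+k}$ of its members, under dilations and rigid motions, along which $\mathbf H\to0$ in $L^2_{\rm loc}$.

\begin{thm}[One-sided \L{}ojasiewicz inequality]\label{thm:loja}
Assume \textup{(H1)}, and assume that no blowup of $\mathcal V$ is the product of a fast filling with $\R^k$. There are $c,C>0$ and a weak neighborhood $\mathcal N$ of $\mu_{\barC}$ with the following property. If $(V,R)\in\mathcal V$ and $\mu\in\mathcal N$, then for some $z=(a,\mathsf A)$,
\begin{equation}\label{eq:loja}
F-\Theta+c\bigl(D_z^2+|q(a)|^2\bigr)\le CG^{1/(1-\theta)} .
\end{equation}
\end{thm}

\begin{cor}\label{cor:shrinker}
Assume \textup{(H1)} and \textup{(H2)}. An integral self-shrinker with bounded area ratios that is sufficiently close to $|\barC|$ has Gaussian area at most $\Theta$. Equality holds only for the minimal cylinders $|\barC_z|$. For cyclic shrinkers it suffices to exclude cyclic fast fillings.
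\end{cor}

Hsiang \cite{Hsiang} constructed embedded minimal hyperspheres in $S^4$ that converge to the suspension of the Clifford torus; see also \cite{Carlotto}. The cones over them converge to $\C_{1,1}\times\R$ and have $\Phi=0$. By Corollary~\ref{cor:shrinker} and Section~\ref{sec:examples}, their densities are eventually strictly less than $\Theta$. So $F-\Theta$ cannot be replaced by $|F-\Theta|$ in \eqref{eq:loja}.

\subsection{Strategy and organization}

\paragraph{(A) Reference cylinders and axial tilt.}
From Fang--Han \cite{FH2} we take the nonminimal reference cylinders and the vector fields behind Lemma~\ref{lem:weighted} and Proposition~\ref{prop:area}. As in Simon \cite{Simon93}, a lower bound for the area then controls the tilt of $V$ in the axial directions. We work on one time slice, so a Lipschitz approximation replaces smooth convergence.

\paragraph{(B) Concentration at the axis.}
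Where the axial tilt and the mean curvature are small, $V$ is close to a product. The absence of fast fillings then gives an inequality between the distances to $\barC_z$ at different transverse scales. This inequality is linear in the squared distance, so it can be integrated along the axis. The result is a tube estimate with any exponent below two. That is the best possible range when oscillatory modes are present.

\paragraph{(C) The sign of the oscillatory modes.}
The tube estimate allows the normalized height to converge to a Gaussian Jacobi field with components $\operatorname{Re}(c\,r^{-(m-2)/2+i|\nu_j|})$ at the axis. No spectral condition excludes these. We use a Pohozaev identity to show that each of them contributes a negative multiple of $|c|^2$ to the Gaussian area. This is the main new step.

\paragraph{(D) The link residual and finite length.}
If the link is not integrable, the reference may have more area than $\barC$, and this could offset the deficit in (C). We show that the part of $V$ near the axis acts on the link only to almost second order. This gives \eqref{eq:loja}, and hence finite length of the rescaled flow.

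\paragraph{Organization.}
Section~\ref{sec:prelim} contains the first variation estimates. Section~\ref{sec:compact} carries out (B) and (C). Section~\ref{sec:proofs} proves Theorems~\ref{thm:main} and~\ref{thm:loja} and Corollary~\ref{cor:shrinker}. Section~\ref{sec:examples} treats quadratic cones by Alexandrov reflection.

\section{Preliminary estimates}\label{sec:prelim}

We write $S$ for the tangent plane of a varifold and for the projection onto it. For integral varifolds $\mathbf H\perp S$ almost everywhere \cite[5.8]{Brakke}. For $\kappa\in\{0,1\}$ put
\[
\dv^\kappa X:=\dv_SX-\tfrac\kappa2Z\cdot X,\qquad \Phi^\kappa:=\mathbf H+\tfrac\kappa2Z^\perp .
\]
For compactly supported $X$, first variation reads
\begin{equation}\label{eq:fv}
\int\bigl(\dv^\kappa X+\Phi^\kappa\cdot X\bigr)e^{-\kappa|Z|^2/4}\dd\mu=0 .
\end{equation}
For an admissible pair, \eqref{eq:admissible} gives $\mu(B_\varrho(Z_0))\le C\varrho^n$ for $\varrho\le1$. By covering,
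\begin{equation}\label{eq:mass}
\int_{\{|Z|\ge L-3\}}(1+|Z|)^6\rho\dd\mu\le Ce^{-L^2/5}\quad(L\ge0),\qquad
\bar\mu\{r<\delta\}\le C\delta^m .
\end{equation}
In particular the axis $\{r=0\}$ is $\mu$-null, and $\int r^{-2}\dd\bar\mu\le C$. Let $X$ be locally Lipschitz and smooth off the axis, with $|X|\le C(1+|Z|)^3$. Applying \eqref{eq:fv} to $\chi(|Z|/R)X$, after mollification, gives
\begin{equation}\label{eq:gfv}
\Bigl|\int\bigl(\dv^1X+\Phi\cdot X\bigr)\dd\bar\mu\Bigr|\le CG^2 .
\end{equation}

We recall Simon's reduction \cite{Simon83}; see also \cite[Proposition~2.1]{FH2}. Give $K$ the $L^2(\Sigma)$ inner product divided by $|S^{m-1}|$. For small $a\in K$ there is a smooth family of embeddings $\mathcal P_a:\Sigma\to S^{N-1}$, with $\mathcal P_0$ the inclusion and $\partial_a\mathcal P_0[b]=b$. Write $\Sigma_a$ for the image, $\C_a$ for its cone, and $\Theta_a$ for the density of $\C_a$. The function $\Theta_a$ is analytic, and $q(a):=\nabla\Theta_a$ satisfies
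\begin{equation}\label{eq:reduced}
q(0)=0,\qquad Dq(0)=0,\qquad|\Theta_a-\Theta|^{1-\theta}\le C|q(a)|,\qquad
\mathbf H_{\C_a}=r^{-1}\mathsf M_aq(a).
\end{equation}
Here $\mathsf M_a$ is a bundle map from the normal bundle of $\Sigma$ to that of $\Sigma_a$. It is smooth in $a$, and $\mathsf M_0=-\mathrm{Id}$. We put $\barC_a:=\C_a\times\R^k$. Its Gaussian area is $\Theta_a$.

\subsection{Linearization on the regular part}

Let $Y$ be a smooth $n$-submanifold. In a tubular neighborhood let $\pi$ be the nearest point projection, and put
\[
u:=Z-\pi(Z),\qquad d:=|u|,\qquad P:=T_{\pi(Z)}Y,\qquad\tau:=|S-P| .
\]
Objects on $Y$ are evaluated at $\pi(Z)$, and $A_u$ is the shape operator in the direction $u$. For a normal field $\psi$ define
\[
X_\psi:=\psi-(\nabla^\perp\psi)^*u,\qquad
\mathcal L^\kappa\psi:=\Delta^\perp\psi+\sum_{i,j}\langle A_{ij},\psi\rangle A_{ij}+\tfrac\kappa2\bigl(\psi-\nabla^\perp_{Z^\top}\psi\bigr).
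\]

\begin{lem}\label{lem:pointwise}
Locally near $Y$, for every $n$-plane $S$, we have $|Su|\le d\tau$ and
\begin{align}
\dv^\kappa u&=\tfrac12\tau^2-\Phi^\kappa_Y\cdot u+O(d\tau+d^2),\label{eq:divu}\\
\dv^\kappa X_\psi&=-\Phi^\kappa_Y\cdot\psi-\langle\mathcal L^\kappa\psi,u\rangle+O(\tau^2+d^2).\label{eq:divX}
\end{align}
\end{lem}

\begin{proof}
The first claim follows from $Pu=0$. We have $D\pi=(I-A_u)^{-1}P$, so $Du=P^\perp-A_uP+O(d^2)$. Since $\operatorname{tr}(SP^\perp)=\tau^2/2$ and $Z\cdot u=\pi(Z)\cdot u+d^2$, this gives \eqref{eq:divu}.

Put $\beta:=\nabla^\perp\psi$, regarded as an ambient matrix with $\beta=P^\perp\beta P$. Then
\[
DX_\psi[\xi]=-A_\psi P\xi+(\beta-\beta^*)\xi+(\beta-A_\psi)A_uP\xi-(D_{P\xi}\beta^*)u+O(d^2|\xi|).
\]
The skew term has no trace on $S$. The first term has trace $-\mathbf H_Y\cdot\psi+O(\tau^2)$, because $P-PSP=O(\tau^2)$. In the two terms linear in $u$ we may replace $S$ by $P$, with error $O(d\tau)$. Their trace on $P$ is $-\langle\mathcal L^0\psi,u\rangle$. Finally,
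\begin{equation}\label{eq:ZX}
Z\cdot X_\psi=\pi(Z)\cdot\psi+\langle\psi-\beta\,\pi(Z),u\rangle .
\end{equation}
Together these give \eqref{eq:divX}.
\end{proof}

In the next lemma $\mathcal U$ is open. The $Y_i$ are closed sets which, in $\mathcal U$, are smooth submanifolds converging smoothly with multiplicity one to $Y$. Outside a fixed tubular neighborhood, $\pi_i$ is any measurable nearest point map and $\tau_i:=1$.

\begin{lem}\label{lem:blowup}
Let $V_i$ be integral varifolds in $\mathcal U$ with $\mu_i\to\iota\mu_Y$, where $\iota\in\{0,1\}$. Let $0<\eta_i\to0$, and suppose that for each compact $\mathcal K\subset\mathcal U$,
\[
\int_{\mathcal K}\bigl(d_i^2+|\Phi_i^\kappa|^2\bigr)\dd\mu_i+\sup_{\mathcal K\cap Y_i}|\Phi^\kappa_{Y_i}|^2=O(\eta_i^2).
\]
Along a subsequence there is a normal field $U\in W^{1,2}_{\rm loc}(Y)$ with the following properties.
\begin{enumerate}
\item[(a)] $\int_{\mathcal K}\tau_i^2\dd\mu_i=O(\eta_i^2)$ for each compact $\mathcal K\subset\mathcal U$.
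\item[(b)] For $\varphi\in C_c(\mathcal U)$ and every continuous vector field $\Psi$,
\[
\int\varphi\,|u_i/\eta_i-\Psi|^2\dd\mu_i\longrightarrow\iota\int_Y\varphi\,|U-\Psi|^2 .
\]
\item[(c)] If $\iota=1$ and $\varphi\in C^2_c(\mathcal U)$, then
\[
\Bigl|\int\varphi\dd\mu_i-\int_{Y_i}\varphi\Bigr|\le C_\varphi\,\eta_i\Bigl(\eta_i+\sup_{Y_i}\bigl(|\varphi\mathbf H_{Y_i}|+|(D\varphi)^\perp|\bigr)\Bigr).
\]
\item[(d)] Suppose that $\iota=1$, that $\Phi^\kappa_i=o(\eta_i)$ in $L^2_{\rm loc}$, and that $\Phi^\kappa_{Y_i}/\eta_i$ converges locally uniformly to a smooth field $\Xi$. Then $U$ is smooth and $\mathcal L^\kappa U=-\Xi$.
\end{enumerate}
\end{lem}

\begin{proof}
We extend the fields of Lemma~\ref{lem:pointwise} by a cutoff in $d_i$, which changes their divergence by $O(d_i^2)$. Part (a) follows from \eqref{eq:fv} with $X=\varphi^2u_i$, from \eqref{eq:divu}, and from Young's inequality. For the rest we use the Lipschitz approximation of Allard and Brakke \cite{Allard,Brakke}. We include its proof because our reference is curved. We work in a compact neighborhood of a given compact set, which we shrink finitely many times.

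Call $Z$ $\epsilon$-good for $V_i$ if its density is a positive integer, $d_i(Z)\le\epsilon$, and
\[
\int_{B_\varrho(Z)}\bigl(\tau_i^2+|\Phi_i^\kappa|^2\bigr)\dd\mu_i\le\epsilon^2\mu_i(B_\varrho(Z))\qquad(0<\varrho<\varrho_0).
\]
By (a) and the Besicovitch covering theorem, there is a compact set $\mathcal G_i$ of $\epsilon$-good points whose complement $\mathcal B_i$ has measure $O(\epsilon^{-2}\eta_i^2)$. Apply the Michael--Simon inequality \cite[18.6]{SimonGMT} to $\varphi^2d_i^2$, smoothed outside the tube. We have $|\nabla^Sd_i^2|+d_i^2|\mathbf H_i|\le Cd_i(\tau_i+d_i+|\Phi_i^\kappa|)$, so $d_i^2=O(\eta_i^2)$ in $L^{n/(n-1)}$. H\"older's inequality gives, for fixed $\epsilon$,
\begin{equation}\label{eq:badheight}
\int_{\mathcal B_i}d_i^2\dd\mu_i=o(\eta_i^2).
\end{equation}
At a good point $\int_{B_\varrho}|\mathbf H_i|\dd\mu_i\le C\mu_i(B_\varrho)$. Hence $e^{C\varrho}\varrho^{-n}\mu_i(B_\varrho(Z))$ is nondecreasing. If $\iota=0$, there are therefore no good points for large $i$, and (b) follows from \eqref{eq:badheight}.

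Let $\iota=1$. Consider any sequence with $\epsilon\to0$, $i\to\infty$, $\varrho\to0$, and $\epsilon$-good points $Z\to Z_\infty\in Y$. By monotonicity and $\mu_i\to\mu_Y$, the density at $Z$ is eventually one. Every limit of $(V_i-Z)/\varrho$ is stationary and integral, has density ratios one at the origin, and has tangent planes $T_{Z_\infty}Y$. So it is this plane with multiplicity one.

Consequently we can fix small $\varrho_1$ and $\epsilon<\varrho_1/4$ such that, for large $i$, good points have density one and satisfy
\begin{gather}
|Z-Z'|\le2|\pi_iZ-\pi_iZ'|\qquad(Z,Z'\in\mathcal G_i),\label{eq:lip}\\
\mu_i\bigl(B_{4\varrho}(Z)\cap\pi_i^{-1}B_\varrho(\bar Z)\bigr)\ge c\varrho^n\qquad(Z\in\mathcal G_i,\ \bar Z\in Y_i,\ |\bar Z-\pi_iZ|\le\varrho\le\varrho_1).\label{eq:fill}
\end{gather}
For \eqref{eq:lip} with $|Z-Z'|\le\varrho_1$ we rescale by $|Z-Z'|$. The lower mass bound at $Z'$ then puts $Z'$ on the limiting plane. For larger distances we use $d_i\le\epsilon$.

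By \eqref{eq:lip}, $\mathcal G_i$ lies in the graph of a uniformly Lipschitz normal field $v_i$ on $Y_i$. The distance $\varrho(\bar Z):=\dist(\bar Z,\pi_i\mathcal G_i)$ tends uniformly to zero on $Y_i$, since $\mu_i\to\mu_Y$. The mass in \eqref{eq:fill} with $\varrho=\varrho(\bar Z)$ lies in $\mathcal B_i$. Vitali's covering lemma thus gives
\[
\mathcal H^n(Y_i\setminus\pi_i\mathcal G_i)\le C\mu_i(\mathcal B_i)=O(\eta_i^2).
\]
Almost everywhere on $\pi_i\mathcal G_i$ we have $|\nabla^\perp v_i|\le C\tau_i$. Hence $v_i/\eta_i$ is bounded in $W^{1,2}$ and subconverges in $L^2$ to a field $U$. With \eqref{eq:badheight} this proves (b).

The graph has area element $1-\mathbf H_{Y_i}\cdot v_i+O(|v_i|^2+|\nabla^\perp v_i|^2)$. Expanding $\varphi$ to first order gives (c). For (d), insert $X_\psi$ in \eqref{eq:fv}, divide by $\eta_i$, and use \eqref{eq:divX}, (a), and (b). This gives the equation weakly, and elliptic regularity applies.
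\end{proof}

\subsection{Gaussian estimates}

Let $(V,R)$ be admissible. After a rotation we take the reference to be $Y=\barC_a$, and we abbreviate $D:=D_{(a,0)}$ and $q:=q(a)$. Fix $\varepsilon>0$ such that $\pi$ is smooth on $\{d<3\varepsilon r\}$, and set $\tau:=1$ outside this set. Put
\[
\vartheta:=\chi\Bigl(\frac d{\varepsilon r}\Bigr),\qquad
\fe^2:=\tau^2+\frac{d^2}{r^2},\qquad
\zeta:=\frac r{\sqrt{1+r^2}},\qquad
\ft:=\sum_{l=1}^k|\partial_{y_l}^\perp|^2 .
\]
We call $\ft$ the \textbf{axial tilt}. The vectors $x-u$ and $\partial_{y_l}$ lie in $P$, so
\begin{equation}\label{eq:perp}
\ft\le C\fe^2,\qquad|x^\perp|\le Cr\fe,\qquad|y^\perp|\le|y|\sqrt{\ft},\qquad
|Z^\perp|\le C(1+|Z|)\bigl(\zeta\fe+\sqrt{\ft}\bigr).
\end{equation}
The \textbf{total excess} is
\[
\eta^2:=D^2+|q|^2+\int\ft\dd\bar\mu .
\]

\begin{lem}\label{lem:weighted}
If $0\le\varphi\le1$ is Lipschitz and smooth off the axis, then
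\begin{equation}\label{eq:cacc}
\int\varphi^2\fe^2\dd\bar\mu\le C\int\bigl(|D\varphi|^2+\varphi^2+\varphi^2r^{-2}\bigr)d^2\dd\bar\mu+C\bigl(G^2+|q|^2\bigr).
\end{equation}
In particular $\int\zeta^2\fe^2\dd\bar\mu\le C(D^2+|q|^2+G^2)$. Moreover, for $L\ge1$,
\begin{equation}\label{eq:moment}
\int\frac{|Z|^2d^2}{1+r^2/L^2}\dd\bar\mu\le C\bigl(\eta^2+L^2G^2\bigr).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:divu}, \eqref{eq:reduced}, and homogeneity, $\dv_S(\vartheta u)\ge\tau^2/4-C(d^2/r^2+|q|^2)$. Also $|Z\cdot\vartheta u|\le d^2$ and $|S\vartheta u|\le d\tau$. Now \eqref{eq:gfv} with $X=\varphi^2\vartheta u$ and Young's inequality give \eqref{eq:cacc}.

Put $Q:=(\vartheta d^2+(1-\vartheta)r^2)/(1+r^2/L^2)$. Its numerator is comparable to $d^2$. We have $|DQ|^2\le CQ$, $Z\cdot DQ\le2Q$, and $Q\le L^2$. Hence
\[
\dv^1(QZ)+Q\,\Phi\cdot Z\le(n+2)Q-\tfrac12|Z|^2Q+C\sqrt Q\,|Z^\perp|+Q|\Phi||Z| .
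\]
By \eqref{eq:perp}, the right side is at most $-\frac14|Z|^2Q+C(d^2+\zeta^2\fe^2+\ft+L^2|\Phi|^2)$. Integration and \eqref{eq:gfv} give \eqref{eq:moment}.
\end{proof}

The next identity is a version of \cite[Proposition~2.7]{FH2} in any codimension. We keep its quadratic terms, since their exact values matter below. For $j\ge1$ put
\[
\Lambda_jh:=jh+th'-\tfrac12t^2h=t^{1-j}e^{t^2/4}\bigl(t^je^{-t^2/4}h\bigr)' .
\]
The equation $\Lambda_jh=1$ has the solutions
\[
h_j^0(t):=\int_0^1s^{j-1}e^{t^2(1-s^2)/4}\dd s,\qquad
h_j^\infty(t):=-\int_1^\infty s^{j-1}e^{t^2(1-s^2)/4}\dd s .
\]
For $t\ge1$ we have $|h_j^\infty|+t|(h_j^\infty)'|\le Ct^{-2}$. For $L\ge1$ define
\[
f:=\chi h_m^0+(1-\chi)h_m^\infty,\quad g:=1-\Lambda_mf,\qquad
f_L:=(1-\chi(\cdot/L))h_k^\infty,\quad g_L:=1-\Lambda_kf_L .
\]
We evaluate $f,g$ at $r$ and $f_L,g_L$ at $|y|$. If $k=0$, put $f_L:=0$ and $g_L:=1$. The function $g$ is supported in $[1,2]$. The functions $g_L$ are uniformly bounded, equal one for $|y|\le L$, and vanish for $|y|\ge2L$. Also $f(0)=1/m$, $f\ge1/m$ on $[0,1]$, and
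\begin{equation}\label{eq:fbounds}
|f|\le C(1+r^2)^{-1},\qquad|f'|/r\le C(1+r^2)^{-2}.
\end{equation}

\begin{prop}\label{prop:area}
Put $I_L:=\int gg_L\dd\bar\mu-\int_{\barC_a}gg_L\rho$ and $\mathsf e^2:=D^2+|q|^2+G^2$. Uniformly in $L\ge1$,
\begin{equation}\label{eq:area}
F-\Theta_a=I_L+\int\Bigl(\frac{f'}r|x^\perp|^2-f\ft\Bigr)\dd\bar\mu+O\bigl(L^{-1}\mathsf e^2+G\mathsf e\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:area-rough}
F-\Theta_a+\frac1m\int\ft\dd\bar\mu\le I_1+C\mathsf e^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $X:=fx+gf_Ly$. Since $\dv_Sx=m+\ft$, $\dv_Sy=k-\ft$, and $Sx\cdot y=-x^\perp\cdot y^\perp$, we get
\[
\dv^1X=1-gg_L+f\ft-\frac{f'}r|x^\perp|^2
-\Bigl(gf_L\ft+g\frac{f_L'}{|y|}|y^\perp|^2+\frac{g'}rf_L\,x^\perp\cdot y^\perp\Bigr).
\]
By \eqref{eq:perp} the bracket is $O(L^{-1}\zeta^2\fe^2)$, and $|X^\perp|\le C\zeta\fe$. Polar integration gives $\int_{\barC_a}gg_L\rho=\Theta_a$. So \eqref{eq:area} follows from \eqref{eq:gfv} and Lemma~\ref{lem:weighted}. For \eqref{eq:area-rough}, use $f\ge1/m$ on $\{r\le1\}$, $\ft\le C\zeta^2\fe^2$ on $\{r\ge1\}$, and $|f'||x^\perp|^2/r\le C\zeta^2\fe^2$.
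\end{proof}

\section{Compactness and the oscillatory modes}\label{sec:compact}

In this section $\mathcal V$ is as in Theorem~\ref{thm:loja}, and constants may depend on it. Put
\[
\sigma_0:=\max\bigl(\{1\}\cup\{2-2\nu_j:\nu_j^2>0\}\bigr)<2 .
\]
Fix $\sigma$ and $\varsigma>0$ with
\begin{equation}\label{eq:sigma}
\sigma_0<\sigma-\varsigma<\sigma+\varsigma<2,\qquad\sigma>2(1-\theta).
\end{equation}

\subsection{Concentration at the axis}

For $l\in\mathbb Z$ put $l_+:=\max\{l,0\}$ and
\[
\mathcal Q_l:=\{r<2^l,\ |y|<2^{l_+}\},\qquad
A_l:=2^{-l\sigma-kl_+}\int_{\mathcal Q_l}\dist(Z,\barC_a)^2\dd\mu .
\]

\begin{lem}\label{lem:scales}
For every $\epsilon>0$ there is an integer $J\ge1$ with the following property. Let $|a|\le1/J$. Let $V$ be obtained from a member of $\mathcal V$ by a rigid motion and a dilation. Suppose that $V$ is defined in $B_{2^{J+1}}$ and that $\int_{B_{2^{J+1}}}\rho_{0,h}\dd\mu\le\frac32\Theta$ for $0<h\le4^J$. Then
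\begin{equation}\label{eq:scales}
A_0\le\epsilon\sum_{|l|\le J}2^{-\varsigma|l|}A_l+J\Bigl(\int_{\mathcal Q_J}\bigl(\ft+|\mathbf H|^2\bigr)\dd\mu+|q(a)|^2\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Otherwise there are counterexamples $V_J,a_J$ with $J\to\infty$. Put $\eta_J^2:=A_0$. These numbers are positive and bounded. Moreover,
\begin{equation}\label{eq:scales-bounds}
A_l\le\epsilon^{-1}2^{\varsigma|l|}\eta_J^2\quad(|l|\le J),\qquad
\int_{\mathcal Q_J}\bigl(\ft+|\mathbf H|^2\bigr)\dd\mu_J+|q(a_J)|^2=o(\eta_J^2).
\end{equation}
By Allard's compactness theorem, a subsequence converges to a stationary integral varifold with $\ft=0$. Testing with $\varphi\,\partial_{y_l}$ shows that its weight is invariant under axial translations. So it is a product $W\times\R^k$.

By \eqref{eq:scales-bounds}, $W$ satisfies \eqref{eq:fast} with exponent $\sigma+\varsigma$. Its density at infinity is at most $\frac32\Theta$, and its blowdowns are supported in $\C$. By the constancy theorem, either $W=0$ or the blowdown is $|\C|$. Since $W$ is not a fast filling, we have $W=0$ or $W=|\C|$. In both cases $\eta_J\to0$.

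Apply Lemma~\ref{lem:blowup} on $\{r>0\}$ with $\kappa=0$. By \eqref{eq:scales-bounds} with a fixed negative $l$, at least half of $A_0$ comes from $\{r\ge2^l\}$. Hence $W=|\C|$, $U\ne0$, and $\mathcal L^0U=0$. For a compactly supported normal field $\psi$,
\[
\dv_S\bigl(\vartheta\langle\psi,u\rangle\partial_{y_l}\bigr)=\vartheta\langle\partial_{y_l}\psi,u\rangle+O(\sqrt{\ft}).
\]
First variation and \eqref{eq:scales-bounds} show that $U$ is independent of $y$.

Put $\tilde v_j(r):=r^{(m-2)/2}\int_\Sigma\langle U(r\omega),\phi_j(\omega)\rangle$. Then $(r\partial_r)^2\tilde v_j=\nu_j^2\tilde v_j$, and \eqref{eq:scales-bounds} gives
\[
\int_0^L\tilde v_j^2\,r\dd r\le C\max\{L^{\sigma-\varsigma},L^{\sigma+\varsigma}\}\qquad(L>0).
\]
Let $L\to\infty$. Since $\sigma+\varsigma<2$, either $\tilde v_j=0$, or $\nu_j>0$ and $\tilde v_j=cr^{-\nu_j}$. Now let $L\to0$. Since $\sigma-\varsigma>2-2\nu_j$, we get $c=0$. Thus $U=0$, a contradiction.
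\end{proof}

\begin{prop}\label{prop:tube}
Let $(V,R)$ be a rotation of a member of $\mathcal V$, and let $|a|$ be sufficiently small. Then
\begin{equation}\label{eq:tube}
\int_{\{r<\delta\}}d^2\dd\bar\mu\le C\delta^\sigma\bigl(\eta^2+G^2\bigr)\qquad(0<\delta\le1).
\end{equation}
\end{prop}

\begin{proof}
For dyadic $\ell\le1$ put $h(\ell):=\ell^{-\sigma}\int_{\{r<\ell\}}d^2\dd\bar\mu$. Since $d\le r$, the supremum $h^*$ of these numbers is finite. Let $\epsilon>0$, and take $J$ from Lemma~\ref{lem:scales}. For $\ell>4^{-J}$ we have $h(\ell)\le C_JD^2$.

Let $\ell\le4^{-J}$, and put $L_\ell:=\min\{4^{-J}/\ell,\,R-2\}$. By \eqref{eq:admissible}, the lemma applies to $\ell^{-1}(V-(0,y_0))$ whenever $|y_0|\le L_\ell$. The set $\{r<2^J\ell,\ |y-y_0|<2^J\ell\}$ lies in $B_R$. On it, $\rho$ is comparable to $e^{-|y_0|^2/4}$ with constants independent of $J$. By \eqref{eq:perp} we also have there
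\[
\ell^2|\mathbf H|^2\le C\bigl(|\Phi|^2+\zeta^2\fe^2+\ft\bigr).
\]
Multiply \eqref{eq:scales} by $\ell^{m+2-\sigma}e^{-|y_0|^2/4}$ and integrate over $|y_0|\le L_\ell$. If $k=0$ there is no integration. Fubini's theorem and Lemma~\ref{lem:weighted} give
\[
\ell^{-\sigma}\int_{\{r<\ell,\ |y|\le L_\ell-\ell\}}d^2\dd\bar\mu
\le C_0\epsilon\sum_{|l|\le J}2^{-\varsigma|l|}h(2^l\ell)+C_J\ell^{2-\sigma}\bigl(\eta^2+G^2\bigr),
\]
where $C_0$ is independent of $J$.

On the rest of $\{r<\ell\}$, either $|y|\ge4^{-J}/(2\ell)$ or $|y|\ge R-3$. In the first region we use \eqref{eq:moment} with $L=1$. In the second we use $d\le\ell$ and \eqref{eq:mass}. In both, the integral of $d^2$ is at most $C_J\ell^2(\eta^2+G^2)$. Hence
\[
h^*\le C_0\epsilon\Bigl(\sum_{l\in\mathbb Z}2^{-\varsigma|l|}\Bigr)h^*+C_J\bigl(\eta^2+G^2\bigr).
\]
For small $\epsilon$ the first term is absorbed.
\end{proof}

\subsection{The area deficit}

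Given $(V,R)$, let the \textbf{fitted parameter} $z=(a,\mathsf A)$ minimize $D_z+D_0^{1/2}|z|$ over a fixed small closed ball. Take $z=0$ if $D_0=0$. Then
\begin{equation}\label{eq:fit}
|z|\le D_0^{1/2},\qquad D_z\le D_{z'}+D_0^{1/2}|z-z'|
\end{equation}
for all $z'$ in the ball. We rotate by $e^{-\mathsf A}$ and use the notation of Section~\ref{sec:prelim}.

\begin{prop}\label{prop:deficit}
There are $c_1,C>0$ and a weak neighborhood $\mathcal N$ of $\mu_{\barC}$ such that, for $(V,R)\in\mathcal V$ with $\mu\in\mathcal N$, the fitted reference satisfies
\begin{equation}\label{eq:deficit}
F-\Theta_a+c_1\eta^2\le CG^2 .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. Normalization.}
Suppose that $\mu_i\to\mu_{\barC}$ and
\begin{equation}\label{eq:contra}
F_i-\Theta_{a_i}+\eta_i^2/i>iG_i^2 .
\end{equation}
The left side is bounded, so $G_i\to0$ and $R_i\to\infty$. By \eqref{eq:mass} and \eqref{eq:fit}, the quantities $D_{0,i}$, $z_i$, $D_i$, and $q_i$ tend to zero. The gradient of $gg_1\rho$ is tangent to $\barC_{a_i}$. So Lemma~\ref{lem:blowup}(c), with normalization $\mathsf e_i$, gives $I_{1,i}=O(\mathsf e_i^2)$. By \eqref{eq:area-rough} and \eqref{eq:contra},
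\[
iG_i^2+\Bigl(\frac1m-\frac1i\Bigr)\int\ft\dd\bar\mu_i\le C\bigl(D_i^2+|q_i|^2+G_i^2\bigr).
\]
Therefore, for large $i$,
\begin{equation}\label{eq:normal}
0<\eta_i^2\le C\bigl(D_i^2+|q_i|^2\bigr)\to0,\qquad G_i=o(\eta_i),\qquad
\liminf_i\frac{F_i-\Theta_{a_i}}{\eta_i^2}\ge0 .
\end{equation}
We will show that $|q_i|+D_i=o(\eta_i)$, which contradicts the first of these statements.

\medskip
\noindent\textbf{Step 2. Strong convergence on the regular part.}
Pass to a subsequence with $q_i/\eta_i\to\xi\in K$. Lemma~\ref{lem:blowup} with $\kappa=1$ gives a smooth normal field $U$ on $\barC\cap\{r>0\}$ with $\mathcal L^1U=r^{-1}\xi$.

Transport $U$ to normal fields $U_i$ on $\barC_{a_i}$ that converge smoothly to $U$. Fix $\mathcal U\Subset\{r>0\}$, and let $Y_i'$ be the graph of $\eta_iU_i$, cut off outside a neighborhood of $\overline{\mathcal U}$. In $\mathcal U$,
\[
\Phi_{Y_i'}=\mathbf H_{\barC_{a_i}}+\eta_i\mathcal L^1U+o(\eta_i)=o(\eta_i).
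\]
By Lemma~\ref{lem:blowup}(b), the $L^2$ distance of $V_i$ to $Y_i'$ in $\mathcal U$ is also $o(\eta_i)$. So the lemma applies again, with references $Y_i'$ and some normalization $\eta_i'=o(\eta_i)$. By part (a), the tangent planes of $V_i$ and $Y_i'$ differ by $o(\eta_i)$ in $L^2_{\rm loc}$. Computing on $Y_i'$, we obtain the following convergence of Radon measures on $\{r>0\}$:
\begin{equation}\label{eq:strong}
\eta_i^{-2}\bigl(d^2,\ \tau^2,\ \ft,\ |x^\perp|^2\bigr)\bar\mu_i\rightharpoonup
\bigl(|U|^2,\ 2|\nabla^\perp U|^2,\ |\nabla_yU|^2,\ |U-r\partial_rU|^2\bigr)\rho\,\mu_{\barC}.
\end{equation}
Lemma~\ref{lem:weighted} and Proposition~\ref{prop:tube} now give
\begin{equation}\label{eq:Ubounds}
\int_{\barC}\bigl(|U|^2+\zeta^2|\nabla^\perp U|^2+|\nabla_yU|^2\bigr)\rho<\infty,\qquad
\int_{\barC\cap\{r<\delta\}}|U|^2\rho\le C\delta^\sigma .
\end{equation}

Expand $U=\sum v_{j\alpha}(r)\phi_j(\omega)H_\alpha(y)$, where the $H_\alpha$ are the orthonormal Hermite polynomials for the axial Gaussian. Put $w:=r^{m-1}e^{-r^2/4}$. Each $v=v_{j\alpha}$ solves
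\begin{equation}\label{eq:ode}
(wv')'=w\Bigl(\mathsf Vv+\frac{\xi_{j\alpha}}r\Bigr),\qquad \mathsf V:=\frac{\lambda_j}{r^2}+\frac{|\alpha|-1}2 .
\end{equation}
The coefficient $\xi_{j\alpha}$ of $\xi$ vanishes unless $\lambda_j=m-1$ and $\alpha=0$. In that case $r$ solves the homogeneous equation, so $(w(rv'-v))'=\xi_{j0}w$. By \eqref{eq:Ubounds}, $w(rv'-v)$ tends to zero along a sequence $r\to\infty$. If $\xi_{j0}\ne0$, it therefore has a nonzero limit at $r=0$. Then $|v|\ge cr^{1-m}$ near zero, contrary to \eqref{eq:Ubounds}. Thus
\begin{equation}\label{eq:qsmall}
\xi=0,\qquad|q_i|=o(\eta_i).
\end{equation}

\medskip
\noindent\textbf{Step 3. The limit of the area identity.}
Let $\Omega_\delta:=\{r<\delta\}\cup\{|Z|>1/\delta\}$. We claim that
\begin{equation}\label{eq:tight}
\lim_{\delta\to0}\limsup_i\eta_i^{-2}\int_{\Omega_\delta}\bigl(d^2+\zeta^2\fe^2\bigr)\dd\bar\mu_i=0 .
\end{equation}
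For $d^2$, use \eqref{eq:tube} together with \eqref{eq:moment}, which gives $\int_{\{|Z|>L\}}d^2\dd\bar\mu\le C(L^{-2}\eta^2+G^2)$. For $\zeta^2\fe^2$, use \eqref{eq:qsmall} and \eqref{eq:cacc} with $\varphi=\zeta\chi(r/\delta)$ and $\varphi=\zeta(1-\chi(2\delta|Z|))$.

On $Y_i'$, both the mean curvature and the normal gradient of $gg_L\rho$ are $O(\eta_i)$. By Lemma~\ref{lem:blowup}(c), replacing $V_i$ by $Y_i'$ changes $I_{L,i}$ by $O(\eta_i'\eta_i)=o(\eta_i^2)$. Passing from $\barC_{a_i}$ to $Y_i'$ leaves $y$ unchanged and increases $r^2$ by $\eta_i^2|U_i|^2$. By \eqref{eq:qsmall}, the area element is $1+\frac12\eta_i^2(|\nabla^\perp U|^2-|A_U|^2)+o(\eta_i^2)$. Hence
\[
\frac{I_{L,i}}{\eta_i^2}\longrightarrow\int_{\barC}g_L\Bigl(\frac g2\bigl(|\nabla^\perp U|^2-|A_U|^2-\tfrac12|U|^2\bigr)+\frac{g'}{2r}|U|^2\Bigr)\rho .
\]
Divide \eqref{eq:area} by $\eta_i^2$. On $\{r\le1\}$ the term $-f\ft$ is nonpositive, so any concentration of it only lowers the limit. The remaining integral converges by \eqref{eq:strong} and \eqref{eq:tight}. Let $i\to\infty$ and then $L\to\infty$. By \eqref{eq:normal} and Parseval's identity,
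\begin{equation}\label{eq:sumb}
0\le\sum_{j,\alpha}\int_0^\infty b(v_{j\alpha})\,w\dd r,
\end{equation}
where
\[
b(v):=\frac g2\bigl(v'^2+\mathsf Vv^2\bigr)+\frac{g'}{2r}v^2+\frac{f'}r(v-rv')^2-\frac{|\alpha|}2fv^2 .
\]
The sum and the integrals converge absolutely by \eqref{eq:fbounds} and \eqref{eq:Ubounds}.

\medskip
\noindent\textbf{Step 4. The Pohozaev identity.}
For $v=v_{j\alpha}$ define
\[
\mathscr P:=w\Bigl(\bigl(\tfrac12-f\bigr)vv'+\frac{rf}2\bigl(v'^2-\mathsf Vv^2\bigr)-\frac{f'}2v^2\Bigr).
\]
Using $(wv')'=w\mathsf Vv$, $(rfw)'=(1-g)w$, and $2\mathsf V+r\mathsf V'=|\alpha|-1$, we find
\[
\frac{\mathscr P'}w=\Bigl(\frac g2+rf'\Bigr)v'^2-2f'vv'+\Bigl(\frac g2\mathsf V+\frac{1-|\alpha|}2f-\frac{(wf')'}{2w}\Bigr)v^2 .
\]
Differentiating $g=1-\Lambda_mf$ gives $(g'+2f')/r=f-(wf')'/w$. Therefore $\mathscr P'=b(v)w$. Since $\mathscr P$ is integrable at infinity, $\int_0^\infty b(v)w\dd r=-\mathscr P(0+)$.

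Put $\tilde v:=r^{(m-2)/2}v$. Since $f=1/m+O(r^2)$, near zero we have
\begin{equation}\label{eq:P0}
\mathscr P=\frac1{2m}\bigl((r\tilde v')^2-\nu_j^2\tilde v^2\bigr)+O\bigl(r^2\tilde v^2+r^4\tilde v'^2\bigr).
\end{equation}
The Frobenius expansions for \eqref{eq:ode} give three cases.
\begin{itemize}
\item If $\nu_j^2<0$, then $\tilde v=\operatorname{Re}(cr^{i|\nu_j|})+O(r^2)$ and $\mathscr P(0+)=|\nu_j|^2|c|^2/(2m)$.
\item If $\nu_j=0$, then $\tilde v=c\log r+c'+O(r^2|\log r|)$ and $\mathscr P(0+)=c^2/(2m)$.
\item If $\nu_j>0$, then \eqref{eq:Ubounds} and $\sigma>2-2\nu_j$ exclude the solution with leading term $r^{-\nu_j}$. So $\tilde v=O(r^{\nu_j})$ and $\mathscr P(0+)=0$.
\end{itemize}
Every term of \eqref{eq:sumb} is thus nonpositive, and so every term vanishes. Hence all oscillatory components of $U$ are zero. Each remaining component is a multiple of
\[
r^{\gamma_j}\,{}_1F_1\Bigl(\frac{\gamma_j+|\alpha|-1}2;\,1+\nu_j;\,\frac{r^2}4\Bigr).
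\]
Unless its series terminates, this function grows like a power of $r$ times $e^{r^2/4}$, and it is not in $L^2(w\dd r)$. The series terminates exactly when $\gamma_j+2l+|\alpha|=1$ for an integer $l\ge0$. By (H1),
\[
U=r\psi+\sum_{l=1}^ky_le_l^\perp\qquad\text{for some }\psi\in K,\ e_l\in\R^N .
\]

\medskip
\noindent\textbf{Step 5. Improving the fit.}
This $U$ is the normal velocity of the family $\barC_z$ at $z=0$ in some direction $\dot z$. Put $z_i':=z_i+\eta_i\dot z$. In the rotated coordinates, on compact subsets of $\{r>0\}$, $\barC_{z_i'}$ is the graph of $\eta_iU_i+o(\eta_i)$ over $\barC_{a_i}$. Everywhere, the distance to $\barC_{z_i'}$ is at most $d+C\eta_i|Z|$. Lemma~\ref{lem:blowup}(b), \eqref{eq:tight}, and \eqref{eq:mass} give $D_{z_i'}=o(\eta_i)$. By \eqref{eq:fit}, $D_i=o(\eta_i)$. Together with \eqref{eq:qsmall}, this contradicts \eqref{eq:normal}.
\end{proof}

\section{\L{}ojasiewicz inequality, uniqueness and rigidity}\label{sec:proofs}

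\subsection{The link residual and the one-sided inequality}

It remains to compare $\Theta_a$ with $\Theta$. The bound $|q(a)|\le\eta$ is too weak for this. We improve it at a nearby parameter.

\begin{lem}\label{lem:residual}
In the setting of Proposition~\ref{prop:tube}, suppose that $F\ge1/2$ and that $\eta+G$ is small. There is $a'\in K$ with
\[
|a'-a|\le C\eta,\qquad|q(a')|\le C(G+\eta^\sigma).
\]
\end{lem}

\begin{proof}
Put $\bar\eta:=(\eta^2+G^2)^{1/2}$. Sum \eqref{eq:tube} over the dyadic shells with $r\ge\bar\eta$, and use \eqref{eq:mass} on $\{r<\bar\eta\}$. This gives $\int r^{-2}d^2\dd\bar\mu\le C\bar\eta^\sigma$. By \eqref{eq:cacc} with $\varphi=1$,
\begin{equation}\label{eq:fulltilt}
\int\fe^2\dd\bar\mu\le C\bar\eta^\sigma .
\end{equation}

Let $b\in K$ be a unit vector, and let $\psi$ be the normal part of $r\,\partial_a\mathcal P_a[b]$ on $\barC_a$. Differentiating the last identity in \eqref{eq:reduced} in the direction $b$ gives
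\[
\mathcal L^0\psi=r^{-1}\mathsf M_aDq(a)b+O(|q|/r).
\]
The mean of $\mathbf H_{\C_a}\cdot\psi$ over $\Sigma_a$ is $-\langle q,b\rangle/\Theta_a$. Since $\Sigma_a$ is connected, we can solve
\[
\Delta_{\Sigma_a}\varpi=\mathbf H_{\C_a}\cdot\psi+\langle q,b\rangle/\Theta_a,\qquad\|\varpi\|_{C^3}\le C|q| .
\]
Put $X:=\vartheta\bigl(X_\psi+(r\nabla_{\Sigma_a}\varpi)\circ\pi\bigr)$. This field is homogeneous of degree one and independent of $y$. By \eqref{eq:ZX}, $Z\cdot X=0$. By \eqref{eq:divX} and homogeneity,
\[
\dv^1X=\frac{\langle q,b\rangle}{\Theta_a}-\frac\vartheta r\langle\mathsf M_aDq(a)b,u\rangle+O\bigl(\fe^2+|q|^2\bigr).
\]
Define $a'$ by
\[
\langle a'-a,b'\rangle:=-\frac{\Theta_a}F\int\frac\vartheta r\langle\mathsf M_ab',u\rangle\dd\bar\mu\qquad(b'\in K).
\]
Since $\int r^{-2}\dd\bar\mu\le C$, we have $|a'-a|\le CD$. The map $Dq(a)$ is symmetric. So \eqref{eq:gfv} and \eqref{eq:fulltilt} give
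\[
|q(a)+Dq(a)(a'-a)|\le C(G+\bar\eta^\sigma).
\]
Taylor's formula and $1<\sigma<2$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loja}]
The left side of \eqref{eq:loja} is bounded, so we may assume that $G$ is as small as we like. After shrinking $\mathcal N$, the quantities $|z|$ and $|F-\Theta|$ are also small. By \eqref{eq:deficit}, so is $\eta$.

Take $a'$ from Lemma~\ref{lem:residual}, and put $\mathsf p:=1/(1-\theta)\le2$. Expand $\Theta_a$ about $a'$. By \eqref{eq:reduced}, and in particular $Dq(0)=0$,
\[
\Theta_a-\Theta\le C|q(a')|^{\mathsf p}+C|q(a')|\eta+\frac{c_1}8\eta^2
\le C\bigl(G^{\mathsf p}+\eta^{\sigma\mathsf p}\bigr)+\frac{c_1}4\eta^2 .
\]
By \eqref{eq:sigma}, $\sigma\mathsf p>2$. So the right side is at most $CG^{\mathsf p}+c_1\eta^2/2$. Adding \eqref{eq:deficit} proves \eqref{eq:loja}.
\end{proof}

\subsection{Continuation and uniqueness}

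\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $(X_0,T)=(0,0)$. Let $\tilde\mu_s$ be the dilation of $\mu_{-e^{-s}}$ by $e^{s/2}$. There are $s_i\to\infty$ with $\tilde\mu_{s_i}\to\mu_{\barC}$.

We first check that the slices restricted to $B_{3s}$ are admissible, with $R=s$, for almost every large $s$. For a fixed small $r_0$, the quantity
\[
\int\Bigl(1-\frac{|X-X_1|^2+2n(t-t_1)}{r_0^2}\Bigr)_+^3\rho_{X_1,t_1-t}\dd\mu_t
\]
is nonincreasing in $t$ \cite[Proposition~4.17]{Ecker}. For $(X_1,t_1)=(0,0)$ it tends to $\Theta$. So at some fixed negative time it is less than $\frac43\Theta$ for all $(X_1,t_1)$ near $(0,0)$. Taking $(X_1,t_1)=(e^{-s/2}Z_0,(h-1)e^{-s})$ with $|Z_0|\le3s+1$ gives \eqref{eq:admissible}.

Let $\mathcal V$ be the family of these slices. If the flow is cyclic, so is every blowup of $\mathcal V$, since cyclicity is preserved under convergence with locally bounded first variation \cite{White}. So either (ii) holds or Theorem~\ref{thm:loja} applies. Assume the latter.

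For compactly supported $\varphi\ge0$, Brakke's inequality takes the form
\begin{equation}\label{eq:brakke}
\int\varphi\rho\dd\tilde\mu_s\Big|_{s_1}^{s_2}\le\int_{s_1}^{s_2}\!\!\int\bigl(-\varphi|\Phi|^2+D\varphi\cdot\Phi+\partial_s\varphi\bigr)\rho\dd\tilde\mu_s\dd s .
\end{equation}
Put $E(s):=F(s)-\Theta+C_0\int_s^\infty e^{-t^2/5}\dd t$. For large $C_0$, the choice $\varphi=\chi(|Z|/s)$ and \eqref{eq:mass} give
\[
E(s_2)-E(s_1)\le-\frac12\int_{s_1}^{s_2}G^2\dd s .
\]
Since $E(s_i)\to0$, the function $E$ is positive and decreases to zero. For almost every large $s$ with $\tilde\mu_s\in\mathcal N$, \eqref{eq:loja} gives $E^{1-\theta}\le CG$, and hence $-(E^\theta)'\ge cG$. Therefore
\begin{equation}\label{eq:length}
\int_{s_1}^{s_2}G\dd s\le CE(s_1)^\theta\qquad\text{if }\tilde\mu_s\in\mathcal N\text{ on }[s_1,s_2).
\end{equation}
Let $\varphi\in C_c^\infty$ with $0\le\varphi\le1$. Apply \eqref{eq:brakke} to $\varphi$ and to $\chi(|Z|/s)-\varphi$. For large $s_1$ we obtain
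\begin{equation}\label{eq:transport}
\Bigl|\int\varphi\rho\dd\tilde\mu_{s_2}-\int\varphi\rho\dd\tilde\mu_{s_1}\Bigr|\le C_\varphi\int_{s_1}^{s_2}G\dd s+E(s_1).
\end{equation}

We may assume that $\mathcal N$ is defined by finitely many of the functions $\varphi\rho$. Take $i$ large, and suppose that $\tilde\mu_s\in\mathcal N$ on $[s_i,s_*)$, where $s_*\ge s_i$. Then
\[
\int_{s_i}^{s_*+1}G\dd s\le CE(s_i)^\theta+\sqrt{2E(s_i)} .
\]
By \eqref{eq:transport}, $\tilde\mu_s\in\mathcal N$ on $[s_i,s_*+1]$. So the flow stays in $\mathcal N$ for all $s\ge s_i$. Letting $s_2\to\infty$ along the given sequence in \eqref{eq:length} and \eqref{eq:transport}, we get
\begin{equation}\label{eq:rate}
\Bigl|\int\varphi\rho\dd\tilde\mu_s-\int_{\barC}\varphi\rho\Bigr|\le C_\varphi E(s)^\theta\longrightarrow0 .
\end{equation}
This proves (i). Finally, $-E'\ge cE^{2-2\theta}$ almost everywhere. So $E(s)=O(s^{-1/(1-2\theta)})$ if $\theta<1/2$, and $E$ decays exponentially if $\theta=1/2$.
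\end{proof}

\subsection{Nearby self-shrinkers}

\begin{proof}[Proof of Corollary~\ref{cor:shrinker}]
Let $V$ be a shrinker, and put $F_\infty:=\int\rho\dd\mu$. First variation with $X=Z$ gives $\int|Z|^2\rho\dd\mu=2nF_\infty$. Hence $(1-2n/L^2)F_\infty\le\int_{B_L}\rho\dd\mu$. So $F_\infty\le\frac32\Theta$ when $V$ is close to $|\barC|$. Huisken's monotonicity formula for the self-similar flow gives $\int\rho_{Z_0,h}\dd\mu\le F_\infty$ for all $Z_0$ and $h$.

Thus the restriction of $V$ to $B_{3R}$ is admissible for every $R\ge10$. Apply Theorem~\ref{thm:loja} to the family of all such pairs, or of all cyclic ones, and let $R\to\infty$. For some $z$,
\[
F_\infty+c\int\dist(Z,\barC_z)^2\rho\dd\mu+c|q(a)|^2\le\Theta .
\]
If $F_\infty=\Theta$, then $\barC_z$ is minimal and contains the support of $V$. The constancy theorem gives $V=|\barC_z|$.
\end{proof}

\section{Examples}\label{sec:examples}

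In this section $\C=\C_{p,q}\subset\R^{m+1}$, with $3\le m=p+q+1\le6$. Its density is
\[
\Theta=\frac{|S^p||S^q|}{|S^{p+q}|}\Bigl(\frac p{p+q}\Bigr)^{p/2}\Bigl(\frac q{p+q}\Bigr)^{q/2}.
\]
For $(p,q)=(1,1),(1,2),(1,3),(1,4),(2,2),(2,3)$ this equals
\[
\frac\pi2,\qquad\frac8{3\sqrt3},\qquad\frac{9\sqrt3\,\pi}{32},\qquad\frac{256}{75\sqrt5},\qquad\frac32,\qquad\frac{16}5\Bigl(\frac35\Bigr)^{3/2}.
\]
So $\Theta<2$ in all cases, and $\Theta\le3/2$ when $p,q\ge2$.

\begin{prop}\label{prop:spectrum}
Condition \textup{(H1)} holds for every $k$, and we may take $\theta=1/2$.
\end{prop}

\begin{proof}
The spectrum is classical; see \cite{SS} or \cite[Proposition~5.1]{FH2}. Spherical harmonics of bidegree $(i,j)$ have eigenvalue
\[
(m-1)\Bigl(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q-1\Bigr).
\]
The constant mode has $\nu_0^2=(m^2-8m+8)/4<0$, so it is oscillatory. All other eigenvalues are nonnegative. The eigenvalue $0$ occurs exactly in bidegrees $(1,0)$ and $(0,1)$, which are the translations. This proves (H1). The eigenvalue $m-1$ occurs exactly in bidegree $(1,1)$, which is generated by rotations. Hence the links $\Sigma_a$ are rotations of $\Sigma$, and $\Theta_a$ is constant.
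\end{proof}

Mazet \cite{Mazet} classified the smooth minimal hypersurfaces asymptotic to $\C_{p,q}$ by Alexandrov reflection. Our fillings may be singular. We adapt his method using two results on stationary integral $m$-varifolds in $\R^{m+1}$, with supports $M_1$ and $M_2$.
\begin{itemize}
\item \textbf{Maximum principle} \cite{Ilmanen}. If $\mathcal H^{m-2}(M_1\cap M_2)=0$ in an open set, then $M_1$ and $M_2$ are disjoint there.
\item \textbf{Hopf lemma} \cite[Theorem~1.10]{HHW}. Let $\mathbb H$ be an open half-space in which the regular parts are disjoint, and let $x\in M_1\cap M_2\cap\partial\mathbb H$. Suppose that all tangent cones of $M_1$ and $M_2$ at $x$ differ from $\partial\mathbb H$ and are smooth with multiplicity one off an $\mathcal H^{m-1}$-null set. Then $M_1$ and $M_2$ are smooth at $x$, with distinct tangent planes.
\end{itemize}

\begin{prop}\label{prop:liouville}
The cone $\C$ has no cyclic fast filling. If $p,q\ge2$, it has no fast filling.
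\end{prop}

\begin{proof}
Let $W$ be such a filling, with support $M$.

\medskip
\noindent\textbf{Step 1. Regularity and decay.}
By monotonicity all densities of $W$ are at most $\Theta<2$. No iterated tangent cone is a union of three half-planes. If $W$ is cyclic, this follows from \cite{White}. If $\Theta\le3/2$, a point of density at least $3/2$ would make $W$ a translate of $|\C|$, which has no such tangent cone. Hence every iterated tangent cone with an $(m-2)$-dimensional spine is a multiplicity-one plane. By dimension reduction, the singular sets of $M$ and of its tangent cones have dimension at most $m-3$.

Each component of $\Reg M$ is therefore stationary in $\R^{m+1}$, with density at least one at infinity. So $\Reg M$ is connected. By analyticity, a reflection of $M$ that shares a nonempty open subset with $M$ equals $M$.

By Allard's theorem, outside a ball $M$ is a normal graph over $\C$, of a function $v$. Interior estimates and \eqref{eq:fast} give
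\begin{equation}\label{eq:decay}
|v|+r|\nabla v|\le Cr^{-\beta}\qquad\text{for some }\beta>(m-2)/2 .
\end{equation}
Let $h:=q|x_1|^2-p|x_2|^2$. Extend $h|_M$ constantly along the normals of $\C$, and cut off in $d/r$ and near the origin. This gives $h_0\in C^1(\R^{m+1})$ such that $h=h_0$ on $M$ outside a ball, and $|Dh_0|\to0$ at infinity.

\medskip
\noindent\textbf{Step 2. Chords.}
Fix a unit vector $e$ in $\R^{p+1}\times\{0\}$ or in $\{0\}\times\R^{q+1}$. A \textbf{chord} is a pair of distinct points $x,x'\in M$ with $x-x'$ parallel to $e$. Its \textbf{height} is $t:=e\cdot(x+x')/2$. The form of $h$ gives
\[
2|t|\le\frac{|h(x)-h(x')|}{|x-x'|}.
\]
Consider chords with $\max\{|x|,|x'|\}\to\infty$. The average of $|Dh_0|$ over the segment from $x$ to $x'$ tends to zero. Also, either $h=h_0$ at both ends, or $|x-x'|\to\infty$ while $h-h_0$ is bounded on $M$. Hence
\begin{equation}\label{eq:chords}
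t\to0\qquad\text{as }\max\{|x|,|x'|\}\to\infty .
\end{equation}
In particular, the supremum $t_0$ of the heights is finite.

\medskip
\noindent\textbf{Step 3. Reflection.}
Suppose that $t_0>0$. Let $\mathbb H:=\{e\cdot x>t_0\}$, and let $M^*$ be the reflection of $M$ in $\partial\mathbb H$. Then $M^*\ne M$, since otherwise there would be arbitrarily distant chords of height $t_0$.

Suppose that $\Reg M$ and $\Reg M^*$ meet at a point of $\mathbb H$. They do not coincide near it, so by the strong maximum principle they cross. Then $M$ meets $M^*+2\epsilon e$ near that point for small $\epsilon>0$. This gives a chord of height $t_0+\epsilon$, which is impossible. So $M\cap M^*\cap\mathbb H$ lies in the union of the singular sets, and by Ilmanen's theorem it is empty.

By \eqref{eq:chords}, a sequence of chords with heights tending to $t_0$ has a convergent subsequence. By the previous paragraph, both ends converge to the same point $x\in M\cap\partial\mathbb H$. If $\partial\mathbb H$ is a tangent cone at $x$, then $M$ is smooth at $x$ by Allard's theorem, and $e\notin T_xM$. Otherwise the Hopf lemma shows that $M$ is smooth at $x$ and that $T_xM$ differs from its reflection. Again $e\notin T_xM$. In both cases there are no chords near $x$, a contradiction.

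Thus $t_0\le0$. Applying this also to $-e$, we see that every chord has height zero. Choose a line parallel to $e$ that meets $\C$ transversally at two regular points. Its large dilates, and the nearby parallel lines, meet $M$ twice. So $M$ shares an open subset with its reflection in $e^\perp$, and is therefore symmetric. These reflections generate $O(p+1)\times O(q+1)$, so $v=v(r)$.

\medskip
\noindent\textbf{Step 4. The radial equation.}
The minimal surface equation for $v$ is
\[
v''+\frac{m-1}rv'+\frac{m-1}{r^2}v=O\bigl(r^{-1}(|v|/r+|v'|)^2\bigr).
\]
Put $\tilde v:=r^{(m-2)/2}v$ and $\mathscr E:=(r\tilde v')^2+|\nu_0|^2\tilde v^2$. Since $\nu_0^2<0$, the equation and \eqref{eq:decay} give $|\mathscr E'|\le Cr^{-2}\mathscr E$ for large $r$. By \eqref{eq:decay}, $\mathscr E\to0$ at infinity. Hence $\mathscr E=0$ for large $r$. So $M=\C$ outside a ball, and by analyticity $W=|\C|$. This contradicts the definition of a fast filling.
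\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Proposition~\ref{prop:spectrum} gives (H1), and Proposition~\ref{prop:liouville} excludes alternative (ii) of Theorem~\ref{thm:main}. Since $\theta=1/2$, the convergence in \eqref{eq:rate} is exponential. A stationary integral varifold is a static Brakke flow whose tangent flows are its tangent cones. This gives the statement on tangent cones.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Allard} W. K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{AA} W. K. Allard and F. J. Almgren, On the radial behavior of minimal surfaces and the uniqueness of their tangent cones, \emph{Ann. of Math.} 113 (1981), 215--265.

\bibitem{Brakke} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{Carlotto} A. Carlotto, Minimal hyperspheres of arbitrarily large Morse index, arXiv:1504.02066.

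\bibitem{CS} O. Chodosh and F. Schulze, Uniqueness of asymptotically conical tangent flows, \emph{Duke Math. J.} 170 (2021).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, Uniqueness of blowups and \L{}ojasiewicz inequalities, \emph{Ann. of Math.} 182 (2015), 221--285.

\bibitem{CL} T. Collins and Y. Li, Uniqueness of some cylindrical tangent cones to special Lagrangians, \emph{Geom. Funct. Anal.} 33 (2023).

\bibitem{Ecker} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{FH1} H. Fang and Y. Han, Uniqueness of tangent flows in mean curvature flow (I): smooth minimal cone, arXiv:2611.22105.

\bibitem{FH2} H. Fang and Y. Han, Uniqueness of tangent flows in mean curvature flow (II): cylinders over smooth minimal cones, arXiv:2611.36928.

\bibitem{FTW} B. Firester, R. Tsiamis, and Y. Wang, Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$, arXiv:2507.22373.

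\bibitem{HL} R. Harvey and H. B. Lawson, Calibrated geometries, \emph{Acta Math.} 148 (1982), 47--157.

\bibitem{HHW} R. Haslhofer, O. Hershkovits, and B. White, Moving plane method for varifolds and applications, arXiv:2003.01505.

\bibitem{Hsiang} W.-Y. Hsiang, Minimal cones and the spherical Bernstein problem I, \emph{Ann. of Math.} 118 (1983), 61--73.

\bibitem{Ilmanen} T. Ilmanen, A strong maximum principle for singular minimal hypersurfaces, \emph{Calc. Var. Partial Differential Equations} 4 (1996), 443--467.

\bibitem{LiSz} Y. Li and G. Sz\'ekelyhidi, Singularity formations in Lagrangian mean curvature flow, preprint, 2024.

\bibitem{LSS} J. Lotay, F. Schulze, and G. Sz\'ekelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.

\bibitem{MN} F. C. Marques and A. Neves, Min-max theory and the Willmore conjecture, \emph{Ann. of Math.} 179 (2014), 683--782.

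\bibitem{Mazet} L. Mazet, Minimal hypersurfaces asymptotic to Simons cones, arXiv:1407.2474.

\bibitem{Schulze} F. Schulze, Uniqueness of compact tangent flows in mean curvature flow, \emph{J. Reine Angew. Math.} 690 (2014), 163--172.

\bibitem{Simon83} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.

\bibitem{SimonGMT} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Simon93} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993), 585--652.

\bibitem{Simon94} L. Simon, Uniqueness of some cylindrical tangent cones, \emph{Comm. Anal. Geom.} 2 (1994), 1--33.

\bibitem{SS} L. Simon and B. Solomon, Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$, \emph{Invent. Math.} 86 (1986), 535--551.

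\bibitem{Simons} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968), 62--105.

\bibitem{Stolarski} M. Stolarski, On the structure of singularities of weak mean curvature flows with mean curvature bounds, arXiv:2311.16262.

\bibitem{Sz} G. Sz\'ekelyhidi, Uniqueness of certain cylindrical tangent cones, arXiv:2012.02065.

\bibitem{White} B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, \emph{Duke Math. J.} 148 (2009), 41--62.

\end{thebibliography}
\end{document}
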